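\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Triangulation complexity and Heegaard gluing distance for closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
Lackenby and Purcell measure a Heegaard splitting by the distance between
its two disc sets in the spine graph of the surface. They conjectured that
this distance is linearly related to the least number of tetrahedra in a
triangulation of the manifold. We prove the conjecture for every splitting
of every closed orientable $3$-manifold, with constants depending only on
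the genus.
\end{abstract}

\section{Introduction}

Let $M$ be a closed orientable $3$-manifold. A \emph{triangulation} of $M$
is a way of building it by identifying faces of tetrahedra in pairs, and the
\emph{triangulation complexity} $\Delta(M)$ is the least number of tetrahedra
needed. Any triangulation gives an upper bound for $\Delta(M)$, but lower
bounds are scarce. Hyperbolic volume gives one, though volume stays bounded
under Dehn filling while $\Delta$ does not.

A second way to build $M$ is to glue two handlebodies $V$ and $V'$ along a
surface $S$ of genus $g\ge 1$. The complexity of the gluing is measured as
follows. A \emph{spine} of $S$ is an embedded graph with no vertices of
valence one, whose complement is a disc. We suppress vertices of valence
two. The \emph{spine graph} $\Sp(S)$ has a vertex for each isotopy class of
spines, and two spines are adjacent if one is obtained from the other by
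contracting an edge. This graph is connected and locally finite, and the
mapping class group acts on it with finite stabilizers and finite quotient.
The \emph{disc set} $\D_V$ consists of the spines which contain the boundary
of a system of disjoint discs cutting $V$ into a ball. We call
\[ d(V,V') = d_{\Sp(S)}(\D_V,\D_{V'}) \]
the \emph{gluing distance} of the splitting. Up to linear error, it is the
least word length of a gluing map which produces the splitting.

Lackenby and Purcell \cite{lp1} showed that the triangulation complexity of a
closed pseudo-Anosov mapping torus is comparable to the translation length
of the monodromy in the mapping class group. They conjectured
\cite[Conjecture 1.7]{lp1} that $\Delta(M)$ is always bounded above and below
by linear functions of $d(V,V')$, and they proved this for $g=1$ \cite{lp2}.

\subsection{Results}

\begin{theorem}\label{main}
For each $g\ge1$ there is a constant $K>0$ with the following property. If
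$M=V\cup V'$ is a genus $g$ Heegaard splitting of a closed orientable
$3$-manifold, then
\begin{equation}
 \tfrac1K\, d(V,V') \le \Delta(M) \le K\,\bigl(d(V,V')+1\bigr).
\end{equation}
\end{theorem}

The manifold may be reducible or toroidal, and the splitting may be
stabilized. The content of the theorem is the left hand bound.

The same argument applies to mapping tori. Fix a word metric on the mapping
class group of a compact orientable surface $S$, where isotopies may move the
boundary, and write $\ell(\phi)$ for the least word length of a conjugate of
$\phi$.

\begin{theorem}\label{tori}
If $S$ is connected and $\chi(S)<0$, there is a constant $K>0$ such that the
mapping torus of every orientation preserving homeomorphism $\phi$ of $S$
satisfies
\[ \tfrac1K\,\ell(\phi)\le\Delta(M_\phi)\le K(\ell(\phi)+1). \]
\end{theorem}

For $S$ closed and $\phi$ pseudo-Anosov this is proved in \cite{lp1}, where
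the extensions to other monodromies and to fibres with boundary are
conjectured.

Waldhausen conjectured that a closed orientable $3$-manifold has only finitely
many splittings of each genus, up to homeomorphism. This follows from work of
Johannson \cite{johannson} and Li \cite{li}. Theorem \ref{main} gives a
quantitative version, which counts all manifolds at once.

\begin{corollary}\label{count}
For each $g$ there is a $K$ such that, up to homeomorphism, there are at most
$K^n$ pairs consisting of a closed orientable $3$-manifold with
$\Delta(M)\le n$ and a genus $g$ Heegaard surface in it.
\end{corollary}

We make no attempt to estimate how the constants grow with $g$.

\subsection{Outline}

The idea of working cell by cell comes from Hoffoss and Maher's comparison of Morse area with
Scharlemann-Thompson width \cite{hm}. They use a sweepout to order the cells
of a decomposition of the manifold, and add the cells one at a time, each at
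a controlled topological cost. In the Margulis tubes, where the cells cannot
be controlled, they substitute standard pieces, and charge for these only
along the boundary of the thick part. Their sweepouts come from thin
position, minimal surfaces and mean curvature flow.

In Section \ref{lower} we give an analogous argument in a minimal triangulation
with $n$ tetrahedra. Almost normal surfaces replace minimal surfaces, and
tightening replaces the flow. These surfaces may cross a tetrahedron a great
many times, so they cut $M$ into many cells. All but $O(n)$ of the cells are
prisms between parallel discs. The prisms form $I$-bundles, and these play
the part of the Margulis tubes. Moving a spine along a tightening sequence,
and treating the $I$-bundles separately, is also the method of \cite{lp1},
which builds on \cite{lackenby2}.

The difficulty is that a spine may look quite different at the two ends of an
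$I$-bundle. For a fibration, only bundles over discs and annuli have to be
crossed, and the annuli already require a delicate argument in \cite{lp1}.
In a handlebody the base can be any surface with boundary. Our new ingredient
is a smooth metric on each normal surface in which parallel discs are
isometric. We use spines made of shortest paths in this metric. Such spines
are classical, see for example \cite{ew}. Because shortest paths rarely cross,
they nearly agree at the two ends of every $I$-bundle simultaneously. This
lets us give each bundle a new cell structure, of size proportional to its
frontier. Only $O(n)$ cells then remain, and we add them one at a time.

Section \ref{upper} contains the right hand bound, which is elementary, and
the proofs of Theorem \ref{tori} and Corollary \ref{count}.

\section{Triangulation complexity bounds gluing distance}\label{lower}

The genus of a disconnected surface is the sum of the genera of its
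components. All surfaces in this section have genus bounded in terms of $g$,
and the constants implied by $O(\cdot)$ depend only on $g$.

\subsection{Spines}

A graph in a closed surface \emph{fills} if every closed curve in its
complement is null-homotopic. The next proposition is a version of the edge
swap argument of \cite{lp1}.

\begin{proposition}\label{swap}
Let $H$ be a graph in a closed connected orientable surface of positive
genus, and let $H'\subset H$ be a subgraph which fills. If a spine
$\mu\subset H$ contains $m$ edges of $H$ which are not in $H'$, then $H'$
contains a spine at distance $O(m)$ from $\mu$.
\end{proposition}

\begin{proof}
Let $e$ be one of the $m$ edges. Deleting the interior of $e$ from $\mu$
leaves a graph whose complement is an annulus with essential core. As $H'$
fills, it contains an arc $a$ running across this annulus. Replace $e$ by $a$,
and prune vertices of valence one. The result is a spine with fewer edges
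outside $H'$. It lies in $\mu\cup a$, and up to homeomorphism there are only
finitely many unions of a spine and an arc. So it is at bounded distance from
$\mu$. Now repeat.
\end{proof}

In particular, every filling graph contains a spine, and two spines in a
graph with $m$ edges are at distance $O(m)$.

\subsection{Marked compression bodies}

A \emph{marking} of a closed surface is a choice of spine for each component
which is not a sphere, and distances between markings are summed over the
components. A compression body $C$ may be disconnected, and its lower
boundary $\partial_-C$ contains no spheres. Whenever a compression produces a
sphere, we fill in the ball it bounds and discard it.

Suppose that $F'$ is obtained from $F$ by compressing along an essential
curve $\gamma$. Markings $\mu$ of $F$ and $\mu'$ of $F'$ are
\emph{compatible} if they can be drawn in $F$, with $\mu'$ disjoint from
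$\gamma$, so that $\mu\cup\mu'\cup\gamma$ is a graph with at most
$30\,\mathrm{genus}(F)$ edges. There are finitely many such configurations up
to homeomorphism. Every $\mu'$ has a compatible $\mu$. Indeed, joining each
side of $\gamma$ to $\mu'$ by an arc gives a filling graph, and we take $\mu$
inside it. If $\gamma$ lies in a torus, we join its two sides to each other.

\begin{definition}
Let $C$ be a compression body with both boundaries marked. A \emph{descent}
is a sequence of marked surfaces leading from $\partial_+C$ to $\partial_-C$.
Each step either crosses an edge in the spine graph of one component, or
compresses along a disc in the part of $C$ not yet crossed and passes to a
compatible marking. The \emph{cost} $c(C)$ is the least length of a descent.
\end{definition}

For a product, the cost is the distance between the two markings. If one
compression body is stacked on another, with matching markings, then the
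cost of the union is at most the sum of the costs. A descent has at most
$2\,\mathrm{genus}(\partial_+C)$ compressions. We call a marked compression
body \emph{rigid} if it has a descent made of compressions alone. A spine has
finitely many symmetries, so there are finitely many rigid compression bodies
of bounded genus, up to homeomorphism.

\begin{proposition}\label{rigid}
A marked compression body $C$ can be made rigid by moving the marking of
$\partial_+C$ a distance $O(c(C))$.
\end{proposition}

\begin{proof}
Suppose that a compression from $\mu$ to $\mu'$ is followed by a step from
$\mu'$ to an adjacent marking $\nu'$. There are finitely many possibilities
for this, up to homeomorphism. So $\nu'$ is compatible with some $\nu$ at
bounded distance from $\mu$, and we may move from $\mu$ to $\nu$ before
compressing. Apply this to each compression in a shortest descent, starting
with the last. Each compression multiplies the length by a bounded factor,
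and there are boundedly many of them.
\end{proof}

For a Heegaard splitting, let $c(V,V')$ be the minimum of $c(V)+c(V')$ over
all markings of $S$. A marking which makes $V$ rigid is within bounded
distance of $\D_V$, by finiteness. Therefore
\begin{equation}\label{dc}
 d(V,V')=O(c(V,V')).
\end{equation}

A \emph{linear splitting} of $M$ is a decomposition into compression bodies
$C_1,\dots,C_{2r}$, with \emph{thick levels}
$\partial_+C_{2i-1}=\partial_+C_{2i}$, \emph{thin levels}
$\partial_-C_{2i}=\partial_-C_{2i+1}$, and
$\partial_-C_1=\partial_-C_{2r}=\emptyset$. \emph{Amalgamation} along a thin
level exchanges the order of the handles on its two sides. Amalgamating along
all the thin levels gives a Heegaard splitting, which up to isotopy does not
depend on any choices \cite{schultens}, \cite[Section 3]{lackenby1}.

\begin{proposition}\label{amalg}
Suppose that $V\cup V'$ is the amalgamation of a linear splitting with at
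most $g$ thick levels, each of genus at most $g$. For any markings of the
levels, $c(V,V')=O(\sum_j c(C_j))$.
\end{proposition}

\begin{proof}
Consider $N=C_{2i}\cup C_{2i+1}$. By Proposition \ref{rigid}, we can make both
pieces rigid by moving the markings of $\partial N$. Then $N$, with its thin
level and its markings, is one of finitely many possibilities. Amalgamation
divides $N$ into two new compression bodies, whose lower boundaries are the
two old thick levels. By finiteness, the new thick level has a marking for
which both have bounded cost. Restoring the original markings of $\partial N$
adds $O(c(C_{2i})+c(C_{2i+1}))$ to their costs.

Stack the new compression bodies on $C_{2i-1}$ and $C_{2i+2}$. This gives a
linear splitting with one fewer thick level, and the total cost has grown by
at most a bounded factor. We do this fewer than $g$ times.
\end{proof}

Our descents will come from surfaces which carry filling graphs. A
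\emph{cellular descent} of $C$ is a sequence of such surfaces leading from
$\partial_+C$ to $\partial_-C$, in which each step is one of the following.
\begin{enumerate}
\item Add, subdivide or delete edges.
\item Isotope a disc bounded by a cycle of the graph, fixing its boundary,
and draw a new graph in it.
\item Compress along a cycle of the graph, using a disc in the part of $C$
not yet crossed.
\end{enumerate}
Its \emph{size} is the total number of edges which occur. An edge which
persists through several steps is counted once.

\begin{proposition}\label{cellular}
If $C$ has a cellular descent of size $m$, and its markings lie in the first
and last graphs, then $c(C)=O(m)$.
\end{proposition}

\begin{proof}
Compression bodies are irreducible, so a compression along an inessential
cycle is a step of the second type. We keep a marking inside the current
graph. Before any edges disappear in a step of the first two types, we move
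the marking off them using Proposition \ref{swap}. Each edge disappears at
most once, so these moves have total length $O(m)$.

At an essential compression, choose a marking $\mu'$ in the new graph and push
it off the compressing curve. Construct a compatible $\mu$ using arcs which
run alongside embedded paths in the graph. Then $\mu$ and the current marking
lie in a common graph with $O(m)$ edges, so the compression costs $O(m)$.
There are boundedly many such compressions. Moving to the given marking at
the end costs a further $O(m)$.
\end{proof}

\subsection{Geodesic markings}

From now until the end of Proposition \ref{body}, $M$ is irreducible and is
not $S^3$. It has a triangulation with $n$ tetrahedra and one vertex, in which
the only normal sphere is the vertex link.

A \emph{normal surface} meets the tetrahedra in triangles and quadrilaterals.
An \emph{almost normal surface} has one exceptional piece. This is either an
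octagon, or two normal discs joined by an unknotted tube parallel to an edge.

Surfaces made of triangles, quadrilaterals and octagons cut the edges, faces
and tetrahedra into \emph{segments}, \emph{$2$-cells} and \emph{$3$-cells}. We
regard each cell as a subset of an abstract simplex, before identifications.
A \emph{prism} is a $3$-cell lying between two parallel discs. However many
surfaces are used, each tetrahedron has at most two $3$-cells which are not
prisms and do not contain a vertex.

A Heegaard surface is \emph{strongly irreducible} if every compressing disc on
one side meets every compressing disc on the other. This includes the case in
which one side is a product. We quote the following existence theorem.

\begin{theorem}\label{an}
Let $W\subset M$ be a connected irreducible submanifold whose boundary is a
normal surface, possibly empty, with no sphere components. Let $\Sigma$ be a
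strongly irreducible Heegaard surface for $W$. Then $\Sigma$ is isotopic in
$W$ to an almost normal surface, unless $W$ is a union of prisms and $\Sigma$
is parallel to a boundary component.
\end{theorem}

The closed case is due to Rubinstein \cite{rubinstein} and Stocking
\cite{stocking}, and the case of a product is in \cite{schleimer} and
\cite{lp1}. For general submanifolds with normal boundary we use the version
given by Bachman \cite[Section 9]{bachman}.

We now put a smooth metric on each type of triangle, quadrilateral and
octagon. It is flat near the boundary, and each side is a geodesic of length
$2$. At a corner on an edge of valence $v$, it contains a flat sector of
radius $1$ and angle $2\pi/v$. These sectors have disjoint interiors, and the
rest of the metric is arbitrary. Any closed surface $F$ made of such discs
inherits a \emph{smooth} Riemannian metric, with two properties.
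\begin{enumerate}
\item[(a)] The two ends of a prism are isometric, by the map which follows
the fibres.
\item[(b)] Each half of each side is a shortest path in $F$, as it is a
radius of a flat disc about its endpoint.
\end{enumerate}
A shortest path in $F$ has no corners. So two shortest paths either have
connected intersection, or meet exactly in their two endpoints. Otherwise we
could exchange subarcs and obtain a shortest path with a corner.

Let $Z$ be a compact connected surface with a path metric and a basepoint.
Subdividing loops finely shows that $H_1(Z;\Z/2)$ is generated by based loops
which are unions of three shortest paths. Also, if a connected subcomplex of a
closed surface carries all of its mod $2$ first homology, then the
complementary regions are discs, by duality. So a component of $F$ of genus
$h\geq 1$ is filled by a union of $6h$ shortest paths.

\begin{definition}
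A marking of $F$ is \emph{geodesic} if, in each component of genus $h$, it
lies in a union of $6h$ shortest paths.
\end{definition}

Two geodesic markings of $F$ lie in a graph with boundedly many edges, so they
are at bounded distance. We fix a geodesic marking on each surface of this
kind.

\subsection{Adding cells}\label{adding}

Let $A$ be an almost normal Heegaard surface for a submanifold $W$ as in
Theorem \ref{an}. We recall how to tighten $A$ to one side, in a form which
refers only to cells.

If $A$ has an octagon, let $A^\circ=A$, and let $W'$ be either side of $A$ in
$W$. If $A$ has a tube, let $A^\circ$ be the normal surface obtained by
compressing it, and let $W'$ be the piece of $W$ cut along $A^\circ$ which
contains the tube. In that case, let $e_0$ be the segment parallel to the
tube.

A segment of $W'$ is \emph{returning} if both of its ends lie on $A^\circ$. A
set $E$ of returning segments determines a surface $\Sigma(E)$, as follows. In
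each $2$-cell $f$, take the frontier of a regular neighborhood of
$\partial f\cap(A^\circ\cup E)$, and discard it if it is a closed curve. The
resulting arcs form curves on the boundary of each $3$-cell, and we cap these
off by disjoint discs.

A returning segment $e\notin E$ is \emph{ready} if it lies in a $3$-cell $q$
and its ends are joined by a path in $\partial q\cap(A^\circ\cup E)$. As
$\partial q$ is a sphere, this is equivalent to saying that one disc of
$\Sigma(E)\cap q$ crosses $e$ twice. A ready segment stays ready as other
segments are added to $E$. We start with $E=\emptyset$ in the octagon case, and
with $E=\{e_0\}$ in the tube case. We then add ready segments, one at a time,
until there are none left.

When $e$ is ready, there is a disc in $q$ between $e$ and $\Sigma(E)$. Isotope
the surface across this disc and past $e$. In the other $3$-cells around $e$
this attaches a band, which may join a disc to itself, and in a $2$-cell it
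may create a closed curve. Compress the non-disc pieces and the closed
curves, and discard spheres lying in a single cell. The result is
$\Sigma(E\cup\{e\})$. These compressions take place in cells containing $e$,
on the side not yet crossed. In the tube case, the same operations lead from
$A$ to $\Sigma(\{e_0\})$.

\begin{proposition}\label{normal}
The final surface $F$ is normal, possibly empty, and lies in the interior of
$W$.
\end{proposition}

\begin{proof}
No segment meeting $\partial W$ is ever added, so $F$ lies in the interior. As
no segment is ready, each disc of $F$ crosses each segment of its $3$-cell at
most once. A $3$-cell which is not adjacent to an octagon meets each edge of
its tetrahedron in at most one segment. The discs in such a cell therefore
meet each edge at most once, and so are normal.

The cell adjacent to the octagon meets one edge in two segments. It meets the
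opposite edge in a segment with both ends on the octagon. That segment is
ready from the start, so it belongs to $E$. Its union with the octagon
separates the other two segments in the boundary of the cell, so no disc
crosses both of them.
\end{proof}

Let $R$ be the region between $A^\circ$ and $F$, where we do not yet fill in
spheres. It is connected and contains no vertex of the triangulation. Every
segment of $R$ either belongs to the final set $E$, or runs from $A^\circ$ to
$F$. The same process may be run in the cells of $R$. The \emph{guts} of $R$
are its $3$-cells which are not prisms, together with the cell containing the
tube, if there is one. Let $k\ge1$ be the number of guts cells.

\subsection{Bounded bundles}

The number of prisms in $R$ is not controlled by $k$, so we replace them.

Let $G\subset\partial R$ be the union of the sides of all the discs of
$\partial R$ which lie in guts cells. This graph has $O(k)$ edges. Cutting $R$
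along the faces of the guts cells, and removing the guts, leaves a union of
$I$-bundles made of prisms. The base $Z$ of each bundle is a compact connected
surface with non-empty boundary, and may be non-orientable. Let $\ell_Z$ be the
number of edges in $\partial Z$, so that $\sum_Z\ell_Z=O(k)$. By (a), $Z$ has a
smooth metric with piecewise geodesic boundary. The horizontal boundary of
the bundle is a locally isometric double cover of $Z$, whose interior is
embedded in $\partial R$.

\begin{proposition}\label{bundles}
Each base $Z$ can be triangulated with $O(\ell_Z)$ triangles, without
subdividing its boundary, so that the following holds. Give $R$ the cell
structure consisting of the guts and the prisms over these triangles. Then
the $1$-skeleton of $\partial R$ contains a marking at distance $O(k)$ from the
geodesic marking.
\end{proposition}

\begin{proof}
Call a boundary curve of $Z$ \emph{essential} if at least one of its lifts is
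not null-homotopic in $\partial R$. A connected subsurface of $\partial R$ has
at most two boundary curves in each essential isotopy class, so $Z$ has
boundedly many essential boundary curves. The closed surface $\widehat Z$
obtained by capping off $Z$ has bounded genus.

Choose an interior point $z\in Z$. Take a shortest path in $Z$ from $z$ to a
vertex of each essential boundary curve. Take also a basis for
$H_1(\widehat Z;\Z/2)$ consisting of loops in $Z$ based at $z$, each made of
three shortest paths with endpoints in the interior. Let $L_Z$ be the union of
all these paths. Their number is bounded.

\emph{The size of $L_Z$.} A shortest path in $Z$ is piecewise geodesic, with
corners only at vertices of $\partial Z$, and it visits each vertex at most
once. Two such paths cross transversely at most once in the interior of $Z$,
away from their endpoints, since otherwise an exchange of subarcs gives a
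shortest path with an interior corner. So $L_Z\cup\partial Z$ is a graph with
$O(\ell_Z)$ edges. As $|\chi(Z)|=O(\ell_Z)$, we can add $O(\ell_Z)$ edges to cut
its complement into discs, and then cone off the discs. This is our
triangulation. Let $H$ be the union of $G$ and the preimages in $\partial R$ of
all the $L_Z$.

\emph{The graph $H$ fills.} The union of $L_Z$ with the caps that it touches is
connected, and carries the homology of $\widehat Z$, so its complement is a
union of discs. Each component of $Z\setminus(L_Z\cup\partial Z)$ is therefore a
disc with holes, and none of the holes is essential. Its lifts to
$\partial R$ have fundamental groups generated by null-homotopic loops. The
remaining components of $\partial R\setminus H$ are discs in the guts.

\emph{Shortest paths cross $H$ rarely.} Let $\alpha$ be a shortest path in
$\partial R$. By (b), it meets each edge of $G$ in boundedly many components.
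Let $Y$ be a component of the horizontal boundary over $Z$. Then $\alpha$ meets
the interior of $Y$ in $O(\ell_Z)$ arcs. Let $\alpha'$ be one of these arcs, and
let $\beta$ be a lift to $Y$ of one of the paths in $L_Z$. Note that $\beta$ is
a shortest path in $Y$.

If $\alpha'$ meets $\beta$ at $x$ and $y$, then the subarc of $\beta$ from $x$ to
$y$ is no longer than the subarc of $\alpha'$. Substituting it into $\alpha$
gives another shortest path in $\partial R$, which must be a smooth geodesic.
Unless $x$ and $y$ are the two endpoints of $\alpha$, this geodesic shares a
segment with $\alpha$, and so equals $\alpha$. Hence $\alpha'\cap\beta$ has at
most two components. Summing over $\alpha'$, $\beta$ and $Y$, we find that
$\alpha\cap H$ has $O(k+\sum_Z\ell_Z)=O(k)$ components.

It follows that the union of $H$ and the geodesic marking is a graph with
$O(k)$ edges. Proposition \ref{swap} now gives the required marking in $H$.
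\end{proof}

\subsection{Bounded moves}

The new cell structure on $R$ has $O(k)$ cells, each of bounded size. The
definitions of $\Sigma(E)$ and of a ready segment make sense in it.

\begin{proposition}\label{same}
In the new cell structure, the process of Section \ref{adding} adds every
returning segment, and ends at a surface which is parallel to $F$ cell by
cell.
\end{proposition}

\begin{proof}
Run the process until it stops. Once one segment of a prism has been added,
its other segments are ready. So if any segment of a bundle has been added,
including one on its frontier, then all of them have. Say that an old segment
is \emph{covered} if it lies in the guts and has been added, or lies in a
bundle whose segments have been added.

Suppose that $e$ is the first segment in the old order which is not covered,
and that it became ready in the $3$-cell $q$. If $q$ is in the guts, then all
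the earlier segments of $q$ have been added, so $e$ has been added or is
ready. If $q$ is a prism in a bundle, then some earlier segment lies in $q$,
so the segments of that bundle have been added. Both cases are
contradictions.

So all the returning segments are added. The final surface agrees with the
old one in the guts. It has one horizontal disc in each prism running from
$A^\circ$ to $F$, and misses the other prisms.
\end{proof}

In the octagon case we tighten $A$ to both sides. In the tube case we tighten
to one side, and compress the tube on the other. In either case, after
filling in spheres, we obtain compression bodies $N_1$ and $N_2$ on the two
sides of $A$, with normal lower boundaries. Let $k(A)$ be the total number of
guts cells in the one or two regions $R$ which we used.

\begin{proposition}\label{sweep}
Give $\partial_-N_1$ and $\partial_-N_2$ their geodesic markings. Then $A$ has a
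marking for which $c(N_1)+c(N_2)=O(k(A))$.
\end{proposition}

\begin{proof}
Work in the new cell structure on a region $R$, and give $\Sigma(E)$ the graph
in which it meets the $2$-skeleton. Suppose that we add a segment $e$ which
lies in $s$ three-dimensional cells, counted with multiplicity. This is one
isotopy of a disc, followed by compressions in the cells around $e$. Each of
those cells has bounded size and contains boundedly many pieces of the
surface. So $O(s)$ new edges are enough to keep the graph filling, to contain
the boundary of the disc and the compressing curves, and to reach the graph
of $\Sigma(E\cup\{e\})$. The sum of $s$ over all segments is $O(k)$. By
Proposition \ref{same}, we obtain a cellular descent from $A$ to $F$ of size
$O(k)$.

In the octagon case, give $A$ its geodesic marking, and apply Propositions
\ref{bundles} and \ref{cellular} on each side.

In the tube case, the graph on $A$ is the $1$-skeleton of $A^\circ$, together
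with boundedly many edges for the tube. Choose any marking in this graph.
Compressing the tube is a cellular descent from $A$ to $A^\circ$ of size
$O(k)$. So again both sides have cellular descents of size $O(k)$, and we apply
Propositions \ref{bundles} and \ref{cellular}.
\end{proof}

\begin{proposition}\label{body}
Let $C\subset M$ be a compression body with normal boundary, with the geodesic
markings. Then $c(C)=O(n)$.
\end{proposition}

\begin{proof}
We subdivide $C$ repeatedly into connected compression bodies with normal
boundary. If a piece $W$ is a union of prisms, then it is a product. By (a),
its two ends are isometric, so it has bounded cost, and we leave it alone.

Otherwise, Theorem \ref{an} gives an almost normal surface $A$ in $W$ which is
parallel to $\partial_+W$. Let $N_1$ be the compression body on the side
towards $\partial_+W$. It is a product, so a descent in it may be reversed.
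Hence $N_1\cup N_2$ is a compression body of cost $O(k(A))$, by Proposition
\ref{sweep}. The rest of $W$ consists of a product above it and boundedly many
compression bodies below it, all with normal boundary. We continue with these
pieces.

We claim that a region $R$ used for $A$ has a cell which is not a prism. This
is clear if $A$ has an octagon. Suppose that $A$ has a tube and $R$ is a union
of prisms. Then $R$ is an $I$-bundle over a closed surface. It has a returning
segment, so $\partial R=A^\circ$ and $F$ is empty. Thus $A$ bounds a handlebody
on the tightened side. As $A$ is not a sphere, the meridian of the tube is
essential, and gives a compression on the other side. This is impossible,
since $A$ is parallel to $\partial_+W$.

The regions $R$ have disjoint interiors and contain no vertices, so between
them they have at most $2n$ cells which are not prisms. The subdivision
therefore stops after at most $2n$ steps, and $\sum k(A)\le 4n$. Adding up the
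costs of the pieces gives $c(C)=O(n)$.
\end{proof}

\begin{proof}[Proof of the left hand bound of Theorem \ref{main}]
Let $n=\Delta(M)$. By \eqref{dc}, it is enough to show that $c(V,V')=O(n)$.

Suppose that the splitting is a connected sum of splittings $V_1\cup V_1'$ and
$V_2\cup V_2'$. The summing curve bounds a disc on both sides. Choosing a
marking of $S$ compatible with optimal markings of the two summands gives
\[ c(V,V')\le c(V_1,V_1')+c(V_2,V_2')+2. \]
Every splitting is a connected sum of at most $g$ splittings, each of which is
irreducible or has genus one. By Haken's lemma \cite{haken}, the manifold of
each summand is irreducible, or is $S^2\times S^1$ with its genus one
splitting. If it is $S^3$, $\mathbb{RP}^3$ or $L(3,1)$, then the splitting is
the standard one of genus one \cite{waldhausen,bo}. These four cases have
bounded cost.

For any other summand $M_i$, Matveev's complexity equals $\Delta(M_i)$.
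Matveev's complexity is additive under connected sum and is at most $\Delta$
\cite{matveev}, so $\Delta(M_i)\le n$. By Jaco and Rubinstein \cite{jr}, a
minimal triangulation of $M_i$ has one vertex, and its only normal sphere is
the vertex link. So we may assume that $M$ satisfies our standing hypotheses,
and that the splitting is irreducible or has genus one.

By Scharlemann and Thompson \cite{st}, see also \cite[Section 3]{lackenby1},
the splitting is then the amalgamation of a linear splitting in which the thin
levels are incompressible and contain no spheres, and each component of a
thick level is strongly irreducible in its piece of $M$ cut along the thin
levels. There are at most $g$ thick levels, each of genus at most $g$. Isotope
the thin levels to be normal, and give them their geodesic markings.

Let $W$ be one of the boundedly many pieces, and let $\Sigma$ be its Heegaard
surface. If $\Sigma$ is parallel to a boundary component, make it normal, and
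apply Proposition \ref{body} to both sides. Otherwise, by Theorem \ref{an}, we
may take $\Sigma$ to be an almost normal surface $A$, and $k(A)\le 2n+1$. Each
side of $A$ consists of one of the $N_j$, stacked on a compression body with
normal boundary. By Propositions \ref{sweep} and \ref{body}, there is a marking
of $A$ for which both sides have cost $O(n)$. Proposition \ref{amalg} now gives
$c(V,V')=O(n)$.
\end{proof}

\section{Gluing distance bounds triangulation complexity}\label{upper}

The remaining bound follows by stacking standard pieces, as in
\cite[Section 2]{lp1}. We include the argument for completeness.

\begin{proof}[Proof of the right hand bound of Theorem \ref{main}]
A spine determines a triangulation of $S$, by coning off the complementary
disc. Up to homeomorphism, there are finitely many pairs $(V,\mu)$ with
$\mu\in\D_V$, and finitely many copies of $S\times I$ with adjacent spines on
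the two ends. Triangulate each of these once, extending the triangulation of
its boundary. A shortest path from $\D_V$ to $\D_{V'}$ expresses $M$ as a union
of $d(V,V')+2$ such pieces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
For the right hand bound, fix a triangulation $\tau$ of $S$. For each generator
$\psi$ of the mapping class group, fix a triangulation of $S\times I$ which
restricts to $\tau$ and $\psi(\tau)$ on the two ends. Stack these according to
a shortest word for a conjugate of $\phi$, using one product layer if the word
is empty.

For the left hand bound, suppose first that $S$ is closed. Then $M_\phi$ is
irreducible with infinite fundamental group, so a minimal triangulation
satisfies our standing hypotheses. Two parallel copies of a normal fibre
divide $M_\phi$ into two products. By Proposition \ref{body}, the geodesic
marking $\mu$ of the fibre satisfies $d(\mu,\phi\mu)=O(\Delta(M_\phi))$. The
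spine graph is equivariantly quasi-isometric to the mapping class group, so
$\ell(\phi)=O(\Delta(M_\phi))$.

If $S$ has boundary, then the double of $M_\phi$ is the mapping torus of the
double $D\phi$ of $\phi$, and it has a triangulation with $2\Delta(M_\phi)$
tetrahedra. So $\ell(D\phi)=O(\Delta(M_\phi))$. Subsurface projection, from the
marking graph of the double of $S$ to that of $S$, is coarsely Lipschitz and
coarsely equivariant under the stabilizer of $S$ \cite{mm}. Hence
$\ell(\phi)=O(\ell(D\phi)+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
By Theorem \ref{main}, each such splitting is determined by a pair $(V,\mu)$
with $\mu\in\D_V$, a path of length $O(n)$ in $\Sp(S)$ starting at $\mu$, and a
system of curves in the last spine which bounds discs in $V'$. There are
boundedly many choices for the first and last of these, and the spine graph
has bounded valence.
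\end{proof}

\end{document}
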